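\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\numberwithin{equation}{section}

\begin{document}

\title[The Littlewood problem with a single shift]{Counterexamples to the
inhomogeneous Littlewood problem with a single shift and to its dual form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $\|x\|$ for the distance from $x$ to the nearest integer. Given a real
quadratic irrational $\alpha$, we construct a transcendental number $\beta$ and
a real number $\delta$ with
$\inf_{q\ge1}q\,\|q\alpha\|\,\|q\beta-\delta\|>0$. Thus the inhomogeneous
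Littlewood conjecture, which was disproved very recently, fails even when
$\alpha=\sqrt2$ and one of the two shifts is zero. We also answer the dual half
of Bugeaud's problem in the negative, and we give counterexamples for systems of
linear forms of every size, with any prescribed irrational shifts.
\end{abstract}

\maketitle

\section{Introduction}

For $x\in\R$, let $\|x\|$ be the distance from $x$ to $\Z$ and let
$|x|_+=\max\{1,|x|\}$. A classical theorem of Khintchine \cite{Kh} tells us that
the multiples of a real number always stay away from some target: for each
$\alpha\in\R$ there is a $\gamma\in\R$ with
$\inf_{q\ge1}q\,\|q\alpha-\gamma\|>0$.

Two numbers are expected to behave differently from one. \textit{Littlewood's
conjecture} asserts that $\inf_{q\ge1}q\,\|q\alpha\|\,\|q\beta\|=0$ for all
$\alpha,\beta\in\R$. It is still open, although its exceptions form a set of
Hausdorff dimension zero \cite{EKL}. The reader may consult \cite{Bu2} for an
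account of the subject.

Our concern here is the version with targets, or \textit{shifts}. When
$1,\alpha,\beta$ are linearly dependent over $\Q$, Khintchine's theorem produces
shifts for which the product is bounded below \cite{Mo}, \cite{Sh}. Is this the
only obstruction? The problem is due to Bugeaud \cite{Bu1}, \cite{Bu2}; see also
\cite[Section 3]{Mo}.

\smallskip
{\bf Problem.} \textit{Suppose that $1,\alpha,\beta$ are linearly independent
over $\Q$ and that $\gamma,\delta\in\R$. Must we have}
\begin{equation}\label{P1}
\inf_{q\ne0}|q|\,\|q\alpha-\gamma\|\,\|q\beta-\delta\|=0\,?
\end{equation}
\textit{Must we have}
\begin{equation}\label{P2}
\inf_{(x,y)\in\Z^2\setminus\{0\}}|x|_+\,|y|_+\,\|x\alpha+y\beta-\gamma\|=0\,?
\end{equation}
\smallskip

Statement (\ref{P1}) is known as the \textit{inhomogeneous Littlewood
conjecture} \cite{CJ}. Both statements hold, for all shifts, for almost every
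pair $(\alpha,\beta)$ \cite{Sh}, and also when $1,\alpha,\beta$ is a basis of a
cubic field \cite{LS}, \cite{Sh}. In the opposite direction, Moshchevitin
\cite{Mo} showed that (\ref{P1}) can fail once the factor $|q|$ is multiplied by
a slowly increasing unbounded function. The very recent preprint \cite{Dis}
removes that function and so disproves (\ref{P1}).

Between (\ref{P1}) and Littlewood's conjecture lies the case of a single shift,
$\gamma=0$. It is far more rigid, since in a counterexample $\alpha$ has to be
badly approximable, and so cannot be built from very good rational
approximations. To our knowledge this case has remained open. For each badly
approximable $\alpha$, the answer is positive for all $\delta$ when $\beta$
belongs to a certain set of badly approximable numbers of full dimension
\cite{HJK}. The lower bounds that we know of for independent pairs need an extra
factor, such as $\log^2q$ for arbitrary $\delta$ \cite{Mo} or
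$\log q\log\log q$ for $\delta=0$ \cite{Ba}. We show that no extra factor is
needed.

\begin{thm}\label{T1}
Let $\alpha$ be a real quadratic irrational. Every non-degenerate interval
contains a transcendental number $\beta$ such that, for some $\delta\in\R$,
$$\inf_{q\ne0}|q|\,\|q\alpha\|\,\|q\beta-\delta\|>0.$$
\end{thm}

Theorem \ref{T1} strengthens the disproof of (\ref{P1}) in two ways: only one
factor is shifted, and $\alpha$ is an algebraic number fixed in advance. Next we
settle the second half of the Problem, for which we know of no earlier
counterexample.

\begin{thm}\label{T2}
There exist algebraically independent real numbers $\alpha,\beta$ such that, in
every non-degenerate interval, the numbers $\gamma$ for which {\rm(\ref{P2})}
fails form a set of Hausdorff dimension $1$.
\end{thm}

Adding variables or forms does not rescue either statement, and irrational
shifts can be prescribed at will.

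\begin{thm}\label{T3}
Let $m,n\ge1$ and let $\gamma_1,\ldots,\gamma_m$ be irrational. There is a dense
set of real $m\times n$ matrices $\Theta$ with algebraically independent entries
such that
$$\inf_{q\in\Z^n}\ \prod_{j=1}^n|q_j|_+\prod_{i=1}^m\|(\Theta q)_i-\gamma_i\|>0.$$
\end{thm}

Our choice of shifts in Theorem \ref{T2} follows the work of Costakis, Tsirivas and Vlachou \cite{CTV} on
common hypercyclic entire functions. The statement to be refuted says that
certain open sets cover a set of parameters. One shows that, at each scale, a
relevant distance is either very small or very large. If the scales grow fast
enough, a nested sequence of intervals then escapes from all the open sets. For
Theorem \ref{T2} we reduce the problem to a situation where this argument
applies almost unchanged. For Theorems \ref{T1} and \ref{T3} there are too many
open sets at each scale. There we show instead that an integer
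point either gives a large product or is a near copy of a point from the
preceding stage.

Some other ideas should be credited. Nested intervals were applied to lacunary
sequences in \cite{Kh}, \cite{dM}, \cite{Po}, and Corollary \ref{C1} below is
essentially contained in these papers. The last step of Section 5 is
Khintchine's transference argument, and the perturbation in Section 6 is a
relative of the folding lemma for continued fractions \cite{MF}.

We do not know whether Theorem \ref{T1} holds for every badly approximable
$\alpha$. Our $\delta$ is close to $1/2$, and the method says nothing about
Littlewood's conjecture itself. Quantitative metric results on (\ref{P1}) appear
in \cite{GV}, \cite{HSSZ}, its $p$-adic analogue is studied in \cite{AGVY},
\cite{CJ}, and the different, ``uniform'' versions are disproved in \cite{Sc1},
\cite{Sc2}.

\section{Some lemmas on nested intervals and boxes}

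Here we collect the tools for choosing parameters. The length of an interval $I$
is written $|I|$.

\subsection{Intervals in $\R$}

The first lemma is a variant of \cite[Corollary 2.1]{CTV} for several sets at
once.

\begin{lem}\label{L1}
Divide a compact interval $I$ into $b$ closed intervals of equal length. Let
$V_1,\ldots,V_p\subset\R$, and suppose that any two points of the same $V_i$ are
at distance either less than $|I|/b$ or greater than $|I|$. Then at least $b-2p$
of the $b$ intervals are disjoint from $V_1\cup\cdots\cup V_p$.
\end{lem}

\begin{proof}
Points of two different, non-adjacent intervals of the division are at a
distance in $[\,|I|/b,|I|\,]$. Hence each $V_i$ meets at most two of the
intervals.
\end{proof}

\begin{cor}\label{C1}
Let $\cA$ be a set of positive integers with at most $K$ elements in each
interval $[x,2x)$, $x>0$. In every non-degenerate compact interval $I$, the
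numbers $\gamma$ with $\inf_{A\in\cA}\|A\gamma\|>0$ form a set of Hausdorff
dimension $1$.
\end{cor}

\begin{proof}
Take an integer $h$ so large that $b:=2^h\ge2Kh+2$. Put $\kappa=1/(4b^2)$ and
$\ell_n=|I|b^{-n}$, and define
$$\cA_n=\cA\cap\Big[\frac1{2b\ell_n},\frac1{2\ell_n}\Big),\qquad
V_A=\{\gamma:\|A\gamma\|<\kappa\}.$$
The set $\cA_n$ has at most $Kh$ elements. For $A\in\cA_n$, the distance between
two points of $V_A$ is either less than $2\kappa/A\le\ell_n/b$ or greater than
$(1-2\kappa)/A>\ell_n$.

Start from $I$. At step $n=0,1,\ldots$ divide each remaining interval, of length
$\ell_n$, into $b$ equal parts. By Lemma \ref{L1} we can keep exactly $b-2Kh$
parts which miss all $V_A$ with $A\in\cA_n$. By the mass distribution principle,
the limit set has dimension at least $\log(b-2Kh)/\log b$. Its points satisfy
$\|A\gamma\|\ge\kappa$ for all but finitely many $A\in\cA$, so its irrational
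points have the required property. Now let $h\to\infty$.
\end{proof}

\subsection{Boxes in $\R^N$}

Call a set $\cG\subset\R^N$ \textit{flexible} if, for every $x\in\cG$ and every
line through $x$ parallel to a coordinate axis, $x$ is a limit of other points
of $\cG$ on that line.

\begin{lem}\label{L2}
If an open set $U$ meets a flexible set $\cG$, then $U\cap\overline{\cG}$
contains a point whose coordinates are algebraically independent.
\end{lem}

\begin{proof}
Let $W$ be an open set meeting $\cG$. If a polynomial vanishes on $W\cap\cG$,
then so do its partial derivatives, since they are limits of difference
quotients taken within $W\cap\cG$. By iteration, the polynomial is zero.

List the non-zero polynomials with integer coefficients as $P_1,P_2,\ldots$. By
the above we can choose compact boxes $U\supset B_1\supset B_2\supset\cdots$
such that the interior of $B_n$ meets $\cG$ and $P_n$ has no zero in $B_n$. The
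compact sets $B_n\cap\overline{\cG}$ are nested and non-empty. Any point of
their intersection will do.
\end{proof}

\section{Three lemmas on quadratic numbers}

Fix a non-square integer $D>9$ and put $\theta=\sqrt D$. The conjugate of
$z\in\Q(\theta)$ is written $z'$. For an integer $\rho\ge12$ we set
$$H=\Z+\tfrac12,\quad R=\Z+\Z\theta,\quad M=\Z+H\theta,\quad
\Omega_\rho=\rho M+H.$$
If $y\in M$, then $y+y'\in\Z$, $|y-y'|\ge3$ and $|yy'|\ge1/4$. It follows that
\begin{equation}\label{eM}
|y|\,|y-y'|\ge1/8\qquad(y\in M).
\end{equation}
Indeed, this is clear for $|y|\ge1$, and otherwise $|y'|\le2|y-y'|$.

For $w\in\Omega_\rho$, the numbers $t\in H$ with $w+t\in\rho M$ form a coset of
$\rho\Z$. The least value $\tau$ of $|t|$ on this coset lies in $[1/2,\rho/2]$.
We define
$$g_\rho(x)=\frac{x-1/4}{x+\rho},\qquad h_\rho(w)=g_\rho(\tau).$$
Since $g_\rho$ is increasing, every $t$ in the coset satisfies
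\begin{equation}\label{eh}
\frac{\tau}{3\rho}\le h_\rho(w)\le g_\rho(|t|)\le\frac{|t|}{\rho}.
\end{equation}
So $h_\rho(w)$ is comparable to $\tau/\rho$. The exact shape of $g_\rho$ serves
to prevent the loss of a constant factor at each step of an induction. Finally,
let
$$F_\rho(w)=\frac{h_\rho(w)\,|w|\,|w'|}{\rho},\qquad
G_\rho(w)=\frac{h_\rho(w)\,|w|\,|w-w'|}{\rho},$$
$$\mu(\rho)=\min\Big\{\frac1{480},\ \inf_{w\in\Omega_\rho}F_\rho(w)\Big\}.$$
As $|ww'|\ge1/4$ on $\Omega_\rho$, we have $\mu(\rho)>0$. Our aim is to keep
$\mu(\rho)$ away from zero along a sequence of values of $\rho$ tending to
infinity.

A \textit{$\rho$-unit} is a number $u\in R$ with $u>1$, $uu'=1$ and
$u-1\in2\rho R$. Suitable powers of a solution of Pell's equation give
arbitrarily large $\rho$-units. Note that $uM=M$ for such $u$.

\begin{lem}\label{L3}
Let $w\in\Omega_\rho$ and let $u$ be a $\rho$-unit.
\begin{itemize}
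\item[(i)] The numbers $w'$, $uw$, $u^{-1}w$ lie in $\Omega_\rho$, and $h_\rho$
and $F_\rho$ have the same values at them as at $w$.
\item[(ii)] We have $|w-w'|\ge3\rho$. If $|w|\le1/4$, then
$|w-w'|\ge(1-1/\rho)|w'|$.
\item[(iii)] If $|w|\ge1/8$, then $G_\rho(w)\ge1/240$.
\item[(iv)] In all cases $G_\rho(w)\ge(1-1/\rho)\mu(\rho)$.
\end{itemize}
\end{lem}

\begin{proof}
The set $M$ is stable under conjugation, and $u^{\pm1}w-w\in\rho R$ because
$2w\in R$. So all four numbers determine the same coset, which gives (i).

Write $w=\rho y-t$ with $y\in M$ and $|t|=\tau$. Then
$|w-w'|=\rho|y-y'|\ge3\rho$. If $|w|\le1/4$, then $|w'|\ge\rho$, and (ii)
follows.

If $|w|\ge1/8$, then $\rho|y|\le|t|+|w|\le10|t||w|$. By (\ref{eh}) and
(\ref{eM}) we get $G_\rho(w)\ge|y||y-y'|/30\ge1/240$, which is (iii). Item (iv)
follows from (ii) and (iii).
\end{proof}

We now pass from $\rho$ to a much larger integer. The next lemma contains the
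alternative on which the construction rests.

\begin{lem}\label{L4}
Let $u$ be a $\rho$-unit, and consider the integers $L=u^2+1+u^{-2}$ and
$r=\rho L$. Then $u^6$ is an $r$-unit. Let $w=ry-t$ with $y\in M$, $t\in H$, and
put
$$v=y-y',\qquad t_1=t-\rho(u^2y+u^{-2}y'),$$
$$w_0=\rho u^2y-t,\qquad w_1=\rho y-t_1.$$
Then $t_1\in H$, $w_0,w_1\in\Omega_\rho$, and
\begin{gather}
w=w_0+\rho y(1+u^{-2})=w_1+\rho vu^{-2},\label{e1}\\
uw_i-(uw_i)'=(u-u^{-1})w+\rho vu^{-3}\qquad(i=0,1),\label{e2}\\
3\rho\le u|w|+\rho|v|u^{-3}.\label{e3}
\end{gather}
In particular, either $|w|\ge\rho/u$ or $|v|>2u^3$.
\end{lem}

\begin{proof}
We have $u^6-1=(u^2-1)u^2L\in2rR$. Since $u^2y\in M$, its trace
$u^2y+u^{-2}y'$ is an integer. This gives $t_1\in H$ and
$w_0,w_1\in\Omega_\rho$. Formula (\ref{e1}) follows by substitution.

For $i=0$, the left side of (\ref{e2}) is
$\rho(u^3y-u^{-3}y')-(u-u^{-1})t$. So is the right side, because
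$(u-u^{-1})L=u^3-u^{-3}$. For $i=1$ we use $w_1'=w_1-\rho v$. The left side
becomes $(u-u^{-1})w_1+\rho vu^{-1}$, and (\ref{e1}) turns this into the right
side. Finally, (\ref{e3}) follows from (\ref{e2}) and Lemma \ref{L3}(ii) applied
to $uw_0$.
\end{proof}

\begin{lem}\label{L5}
For every sufficiently large $\rho$-unit $u$, the integer
$r=\rho(u^2+1+u^{-2})$ satisfies $\mu(r)\ge(1-3/\rho)\mu(\rho)$.
\end{lem}

\begin{proof}
Let $w\in\Omega_r$ satisfy $F_r(w)<1/480$. It is enough to prove that
\begin{equation}\label{goal}
F_r(w)\ge(1-o(1))(1-1/\rho)^2\mu(\rho).
\end{equation}
Here and below, $o(\cdot)$ and $O(\cdot)$ refer to $u\to\infty$ with $D$ and
$\rho$ fixed, and they are uniform in $w$.

By Lemma \ref{L3}(i) we may multiply $w$ by a power of the $r$-unit $u^6$ and
conjugate it. So we may assume that
$$|w|\le|w'|\le u^6|w|.$$
Then $F_r(w)\ge G_r(w)/2$, and Lemma \ref{L3}(iii) gives $|w|<1/8$. Write
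$w=ry-t$ with $|t|$ minimal, and use the notation of Lemma \ref{L4}. From
$w-w'=rv$ we get $\rho u^2|v|\le r|v|\le2u^6|w|$. Inserting this in (\ref{e3})
gives
\begin{equation}\label{low}
|w|\ge\rho/u.
\end{equation}
Also $|w'|=(1+o(1))r|v|$, so that
\begin{equation}\label{eF}
F_r(w)=(1+o(1))\,g_r(|t|)\,|v|\,|w|.
\end{equation}

Put $a=\rho|y|$ and $b=\rho|v|u^{-2}$. We have $r|y|=|t+w|\le2|t|$, hence
$g_r(|t|)\ge|y|/6$ by (\ref{eh}). Thus $|y||v||w|=O(1)$, and (\ref{low}) yields
$ab=O(1/u)$. On the other hand, (\ref{e1}) gives
\begin{equation}\label{et}
t_1=\rho y+\rho vu^{-2}-w.
\end{equation}
Since $|t_1|\ge1/2$, we get $a+b\ge3/8$. So the larger of $a,b$ is at least
$3/16$ and the smaller is $O(1/u)$. We claim that for one of the indices
$i=0,1$,
\begin{equation}\label{claim}
F_r(w)\ge(1-o(1))\Big(1-\frac1\rho\Big)
\frac{h_\rho(w_i)\,|w_i'|\,|w|}{\rho}.
\end{equation}

\smallskip
{\bf Case I:} $a\ge b$. Then $b=O(1/u)$, and $|w_1|\le1/4$ by (\ref{e1}). Since
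$|t|=La+O(1)$ and $a\ge3/16$,
$$g_r(|t|)=(1+o(1))\frac{a}{a+\rho}.$$
Now $a=|t_1+w_1|\ge|t_1|-1/4$, whence
$a/(a+\rho)\ge g_\rho(|t_1|)\ge h_\rho(w_1)$. By Lemma \ref{L3}(ii),
$\rho|v|=|w_1-w_1'|\ge(1-1/\rho)|w_1'|$. Substituting in (\ref{eF}) proves
(\ref{claim}) with $i=1$.

\smallskip
{\bf Case II:} $a<b$. Then $a=O(1/u)$. By (\ref{e1}) and (\ref{et}) we have
$|w_0|\le1/4$ and $\big|b-|t_1|\big|\le1/4$. Moreover $|t|\le La+1=o(r)$ and
$|v|/r=(1+o(1))b/\rho^2$. Let $s$ be the smaller and $S$ the larger of $|t|$ and
$|t_1|$. Then (\ref{eF}) gives
\begin{equation}\label{eS}
F_r(w)\ge(1-o(1))\,(s-\tfrac14)(S-\tfrac14)\,|w|/\rho^2.
\end{equation}
Together with (\ref{low}), this shows that $s=O(\sqrt u)$.

Both $w_0+t=\rho u^2y$ and $w_0+t_1=-\rho(u^2y)'$ belong to $\rho M$. Hence
$h_\rho(w_0)\le g_\rho(s)$. The same two formulas give $w_0'=-(w_0+t+t_1)$.
Therefore
$$|w_0'|\le S+s+\tfrac14,\qquad 3\rho\le|w_0-w_0'|\le2S+\tfrac12.$$
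The second inequality implies $S-\frac14\ge\rho$, and so
$$\frac{S-1/4}{|w_0'|}\ge\frac{S-1/4}{S+s+1/4}\ge\frac{\rho}{\rho+s+1/2}
\ge\Big(1-\frac1\rho\Big)\frac{\rho}{\rho+s}.$$
Substituting in (\ref{eS}) proves (\ref{claim}) with $i=0$.

\smallskip
It remains to deduce (\ref{goal}). Suppose first that we are in Case I, or in
Case II with $s=|t_1|$. Then $\rho|v|u^{-3}=b/u=o(1)$. Put
$z=(uw_i)'\in\Omega_\rho$. We have $|z|=|w_i'|/u$ and $h_\rho(z)=h_\rho(w_i)$,
while (\ref{e2}) and (\ref{low}) give $|z-z'|=(1+o(1))u|w|$. So the last
fraction in (\ref{claim}) equals $(1+o(1))G_\rho(z)$, and Lemma \ref{L3}(iv)
gives (\ref{goal}).

Suppose finally that we are in Case II with $s=|t|$. Then
$a=|t+w|/L=O(u^{-3/2})$. By (\ref{e1}) and (\ref{low}),
$|w|=(1+o(1))|w_0|$. So the last fraction in (\ref{claim}) equals
$(1+o(1))F_\rho(w_0)$, and (\ref{goal}) follows again.
\end{proof}

\section{Proof of Theorem \ref{T1}}

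Write $\alpha=(P+\theta)/Q$, where $P$ and $Q\ne0$ are integers and
$\theta=\sqrt D$ with $D>9$. Let $I$ be a non-empty open interval. Choose an
integer $\rho_0\ge12$ and a number $\beta_0\in I$ with
$\beta_0\equiv\rho_0\theta\pmod 1$. Since $M$ is dense in $\R$, we can also
choose $\zeta_0\in M$ with $|\rho_0\zeta_0|\le1/32$. Put
$$C=3+|\zeta_0'|,\qquad c_0=\frac{\mu(\rho_0)}2,\qquad
c_1=\frac{c_0}{3C\rho_0}<\frac1{100}.$$

Given numbers $u_1,\ldots,u_J$, where $J\ge0$, define
$$\rho_j=\rho_{j-1}(u_j^2+1+u_j^{-2}),\qquad\zeta_j=\zeta_{j-1}u_j^{-2}
\qquad(1\le j\le J),$$
and let $\delta_j=\frac12+\rho_j\zeta_j$ for $0\le j\le J$. We call the sequence
\textit{admissible} if each $u_j$ is a $\rho_{j-1}$-unit which is large enough
for Lemma \ref{L5} and satisfies
\begin{equation}\label{grow}
u_j\ge3C\rho_{j-1}^2.
\end{equation}
Fix an admissible sequence. Since $\rho_j\ge3\rho_{j-1}$, we have
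$\sum_j3/\rho_j<1/2$, and Lemma \ref{L5} gives $\mu(\rho_j)\ge c_0$ for all $j$.
Next, $\zeta_j\in M$ and
$\rho_j\zeta_j=\rho_0\zeta_0\prod_{i\le j}(1+u_i^{-2}+u_i^{-4})$. The product is
at most $2$, so
\begin{equation}\label{ez}
|\rho_j\zeta_j|\le\tfrac1{16},\qquad|\zeta_j'|\le|\zeta_0'|\rho_j,\qquad
|\delta_j-\delta_{j-1}|\le u_j^{-2}.
\end{equation}
For $y\in R\setminus\{0\}$ let
$$N(y)=|yy'|\ge1,\qquad\Delta_j(y)=N(y)\,\|\rho_jy-\delta_j\|.$$

\smallskip
{\bf Claim.} \textit{Suppose that $\Delta_j(y)<c_1$. Then $j\ge1$, the number
$x_j=N(y)\rho_{j-1}/u_j$ is less than $c_1$, and there is a $y^*\in R$ with}
$$N(y^*)=N(y),\qquad\Delta_{j-1}(y^*)\le\Delta_j(y)+17x_j^2.$$

Replacing $y$ by $-y'$ changes neither $N$ nor $\Delta_j$, since $y+y'\in\Z$. So
we may assume that $|y|\le|y'|$, and then $|y'|\ge1$. Choose $t\in H$ such that
$$w=\rho_j(y-\zeta_j)-t\in\Omega_{\rho_j}$$
satisfies $|w|=\|\rho_jy-\delta_j\|<1/16$. By (\ref{ez}) we have
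$|\rho_jy-t|\le1/8$, and therefore
\begin{equation}\label{ey}
|t|\le\tfrac43\rho_j|y|,\qquad\|\rho_jy\|\ge\tfrac38.
\end{equation}
Put $v=(y-\zeta_j)-(y-\zeta_j)'$. Then $|w'|=|w-\rho_jv|\le2\rho_j|v|$, and
(\ref{ez}) gives $|v|\le C\max\{|y'|,\rho_j\}$. By (\ref{eh}) and (\ref{ey}),
$$c_0\le F_{\rho_j}(w)\le3|y||v||w|
\le3C\,\Delta_j(y)\max\{1,\rho_j/|y'|\}.$$
As $\Delta_j(y)<c_1$, this forces $\rho_j/|y'|>\rho_0$. Hence $j\ge1$ and
$|y'|<\rho_j$.

Write $\rho=\rho_{j-1}$, $u=u_j$ and $N=N(y)$. By (\ref{grow}),
$|v|\le C\rho_j\le3C\rho u^2\le u^3$. The alternative of Lemma \ref{L4}, applied
with $y-\zeta_j$ in place of $y$, now gives $|w|\ge\rho/u$. Thus
$x_j\le\Delta_j(y)<c_1$.

To find $y^*$, note that
\begin{equation}\label{mod}
\rho_jy=\rho u^2y+\rho y(1+u^{-2})\equiv\rho y+\rho(y-y')u^{-2}\pmod1.
\end{equation}
By (\ref{ey}) we get $2\rho|y|+\rho|y'|u^{-2}\ge3/8$. This leaves two
possibilities.

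\smallskip
{\bf Case I:} $\rho|y|\ge1/8$. Then $|y'|\le8\rho N$, and we take $y^*=y$.

{\bf Case II:} $\rho|y'|u^{-2}\ge1/8$. Then $|y|\le8\rho Nu^{-2}$, and we take
$y^*=u^2y$.

\smallskip\noindent
In both cases (\ref{mod}) gives $\|\rho_jy-\rho y^*\|\le16\rho^2Nu^{-2}$. Adding
the bound for $|\delta_j-\delta_{j-1}|$ from (\ref{ez}) and multiplying by $N$,
we obtain the Claim.

\smallskip
We deduce that
\begin{equation}\label{fin}
\Delta_J(y)\ge c_1/2\qquad\text{for all }y\in R\setminus\{0\}.
\end{equation}
Suppose that $\Delta_J(y_J)<c_1/2$ for some $y_J$. Define $y_{j-1}=y_j^*$ for as
long as $\Delta_j(y_j)<c_1$. All the $y_j$ have the same value of $N$, so
(\ref{grow}) gives $x_{i+1}\le x_i/2$. If the Claim has been applied at the
indices $J,\ldots,j$, then
$$\Delta_{j-1}(y_{j-1})\le\Delta_J(y_J)+17\sum_{i=j}^Jx_i^2
<\frac{c_1}2+23c_1^2<c_1.$$
So the process reaches $\Delta_0(y_0)<c_1$, which the Claim forbids. This proves
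(\ref{fin}).

Now put
$$\beta_J=\beta_0+2\theta\sum_{j=1}^J\rho_{j-1}u_j^{-2}.$$
Formula (\ref{mod}) holds for every $y\in R$. With $y=\theta$ it shows that
$\beta_J\equiv\rho_J\theta\pmod1$. Let $q\ne0$ be an integer, choose $p\in\Z$
with $|q\alpha-p|=\|q\alpha\|$, and take
$$y=Q(q\alpha-p)=qP-pQ+q\theta\in R\setminus\{0\}.$$
Then $\rho_Jy\equiv q\beta_J\pmod1$, $|y|=|Q|\,\|q\alpha\|$ and
$|y'|\le(|Q|+2\theta)|q|$. From (\ref{fin}) we get
\begin{equation}\label{end}
|q|\,\|q\alpha\|\,\|q\beta_J-\delta_J\|\ge\frac{c_1}{2|Q|(|Q|+2\theta)}
\qquad(q\ne0).
\end{equation}
The right side does not depend on the admissible sequence.

Let $\cG$ be the set of the numbers $\beta_J$ arising from all admissible
sequences. Each such sequence can be extended by an arbitrarily large unit, so
$\cG\subset\R$ is flexible. It contains $\beta_0\in I$. By Lemma \ref{L2} there
is a transcendental number $\beta\in I\cap\overline{\cG}$. Take points of $\cG$
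converging to $\beta$. The corresponding shifts $\delta_J$ lie in
$[7/16,9/16]$, so along a subsequence they converge to some $\delta$. Passing to
the limit in (\ref{end}) for each fixed $q$ finishes the proof. \qed

\section{Proof of Theorem \ref{T2}}

We construct the continued fractions
$$\alpha=[0;a_0,b_0,a_2,b_2,\ldots],\qquad\beta=[0;a_1,b_1,a_3,b_3,\ldots].$$
Start from $d_0=d_1=1$ and $k_{-2}=k_{-1}=0$, and at step $j=0,1,\ldots$ put
$$k_j=a_jd_j+k_{j-2},\qquad d_{j+2}=b_jk_j+d_j.$$
Let $\xi_j$ stand for $\alpha$ if $j$ is even and for $\beta$ if $j$ is odd.
Then $d_j,k_j,d_{j+2}$ are the denominators of consecutive convergents of
$\xi_j$, so
\begin{equation}\label{cf}
\|d_j\xi_j\|\le1/k_j,\qquad\|k_j\xi_j\|\le1/d_{j+2}.
\end{equation}
We require that
\begin{equation}\label{req}
d_{j+1}\mid k_j,\qquad k_j\ge2k_{j-1},\qquad k_j\ge2d_jd_{j+1}.
\end{equation}
If $d_j$ and $d_{j+1}$ are coprime, there are arbitrarily large $a_j$ for which
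(\ref{req}) holds. Then $d_{j+2}\equiv d_j\pmod{d_{j+1}}$ for any $b_j\ge1$. So
$d_{j+1}$ and $d_{j+2}$ are coprime, and the construction can go on.

List the non-zero polynomials in two variables with integer coefficients as
$P_0,P_1,\ldots$. Steps $2i$ and $2i+1$ end with convergents $\alpha_i$ of
$\alpha$ and $\beta_i$ of $\beta$, and each step has infinitely many possible
outcomes. We arrange first that $P_i(\alpha_i,\cdot)$ is not the zero
polynomial, and then that $P_i(\alpha_i,\beta_i)\ne0$. By taking $a_{2i+2}$ and
$a_{2i+3}$ large, we confine $(\alpha,\beta)$ to a box on which $P_i$ has no
zero. In this way $\alpha$ and $\beta$ become algebraically independent.

Let $\cA$ consist of all the $k_j$, $j\ge0$, and of all products $d_js$, where
$s\le d_{j+1}$ is the denominator of a convergent of $d_j\xi_{j+1}$. An interval
$[x,2x)$ contains at most one $k_j$. For each $j$ it contains at most two of the
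products, since denominators of convergents at least double in two steps. The
products with index $j$ lie in $[d_j,d_jd_{j+1}]$, and $d_{j+2}>2d_jd_{j+1}$, so
at most two indices $j$ contribute. Thus Corollary \ref{C1} applies to $\cA$
with $K=5$.

We show that for all real $X,Y\ge1$ there is an $A\in\cA$ with
\begin{equation}\label{dir}
A\le XY,\qquad\|A\alpha\|\le1/X,\qquad\|A\beta\|\le1/Y.
\end{equation}
Let $X_j$ be $X$ for even $j$ and $Y$ for odd $j$. Take the largest $j$ with
$d_j\le X_j$. Then $X_j<d_{j+2}$ and $X_{j+1}<d_{j+1}$.

\smallskip
{\bf Case I:} $XY\le k_j$. Let $s$ be the largest denominator of a convergent of
$d_j\xi_{j+1}$ with $s\le X_{j+1}$, and put $A=d_js\le XY$. Then
$\|A\xi_{j+1}\|\le1/X_{j+1}$, and (\ref{cf}) gives
$\|A\xi_j\|\le s/k_j\le1/X_j$.

\smallskip
{\bf Case II:} $XY>k_j$. Put $A=k_j$. By (\ref{cf}) and (\ref{req}),
$\|A\xi_j\|\le1/X_j$ and
$$\|A\xi_{j+1}\|\le\frac{k_j}{d_{j+1}}\,\|d_{j+1}\xi_{j+1}\|
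\le\frac{k_j}{d_{j+1}k_{j+1}}\le\frac1{X_{j+1}}.$$

This proves (\ref{dir}). Now suppose that
$\kappa:=\inf_{A\in\cA}\|A\gamma\|>0$. Given $x,y\in\Z$, apply (\ref{dir}) with
$X=4|x|_+/\kappa$ and $Y=4|y|_+/\kappa$. We find
\begin{align*}
\kappa\le\|A\gamma\|
&\le A\|x\alpha+y\beta-\gamma\|+|x|\,\|A\alpha\|+|y|\,\|A\beta\|\\
&\le XY\|x\alpha+y\beta-\gamma\|+\kappa/2.
\end{align*}
Hence $|x|_+|y|_+\|x\alpha+y\beta-\gamma\|\ge\kappa^3/32$, and Corollary
\ref{C1} yields the theorem. \qed

\section{Proof of Theorem \ref{T3}}

For a real $m\times n$ matrix $\Theta$ and $q\in\Z^n$ let
$$\Pi(\Theta,q)=\prod_{j=1}^n\big|q_j+\tfrac12\big|
\prod_{i=1}^m\|(\Theta q)_i-\gamma_i\|,\qquad
\nu(\Theta)=\inf_q\Pi(\Theta,q).$$
Since $|q_j+\frac12|\le2|q_j|_+$, it is enough to find a dense set of matrices
with algebraically independent entries and $\nu>0$.

Let $\Theta$ be rational, with common denominator $d$. The numbers
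$\|(\Theta q)_i-\gamma_i\|$ take finitely many values, none of them zero. If
$\sigma$ is the least of these, then $\nu(\Theta)\ge2^{-n}\sigma^m>0$. We show
that any one entry of $\Theta$ can be moved slightly at almost no cost. By
symmetry we consider the entry in position $(1,1)$.

Fix $0<\eta<1/4$. Since $d\gamma_1$ is irrational, there are arbitrarily large
multiples $k$ of $d^2$ for which $-k\gamma_1$ is within $\eta$ of
$d\Z+\frac12$. Let $\Theta_k$ be obtained by adding $1/k$ to the entry $(1,1)$.
Given $q\in\Z^n$, choose $p\in\Z$ such that $y=(\Theta q)_1-p-\gamma_1$
satisfies
$$|y+q_1/k|=\|(\Theta_kq)_1-\gamma_1\|.$$
As $k((\Theta q)_1-p)\in d\Z$, there is an integer $q_1^*\equiv q_1\pmod d$ with
$|ky+q_1-(q_1^*+\frac12)|\le\eta$. Put
$$a=\big|q_1+\tfrac12\big|,\qquad a^*=\big|q_1^*+\tfrac12\big|,\qquad
s=\|(\Theta q)_1-\gamma_1\|\ge\sigma.$$
Let $W\ge2^{-n}\sigma^m$ be defined by $\Pi(\Theta,q)=asW$. Replacing $q_1$ by
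$q_1^*$ does not change $\Theta q$ modulo $\Z^m$, so
\begin{equation}\label{old}
\min\{a,a^*\}\,sW\ge\nu(\Theta).
\end{equation}
The choice of $q_1^*$ also gives
\begin{equation}\label{new}
\Pi(\Theta_k,q)\ge(1-2\eta)\frac{aa^*W}{k},\qquad ks\le k|y|\le a+a^*+1.
\end{equation}
Let $k$ be so large that $\eta\sigma k\ge1$ and
$2^{-n}\eta^2\sigma^{m+2}k\ge\nu(\Theta)$.

\smallskip
{\bf Case I:} $\min\{a,a^*\}\ge\eta\sigma k$. Then (\ref{new}) gives
$\Pi(\Theta_k,q)\ge(1-2\eta)\nu(\Theta)$.

\smallskip
{\bf Case II:} $\min\{a,a^*\}<\eta\sigma k$. Then
$\max\{a,a^*\}\ge(1-2\eta)ks$. By (\ref{old}) and (\ref{new}),
$\Pi(\Theta_k,q)\ge(1-2\eta)^2\nu(\Theta)$.

\smallskip
Thus $\nu(\Theta_k)\ge(1-2\eta)^2\nu(\Theta)$ for arbitrarily large $k$. Since
$\eta$ can be arbitrarily small, the set $\cG_c$ of rational matrices with
$\nu>c$ is flexible for every $c>0$. Any non-empty open set $U$ of matrices
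contains a rational matrix, and so meets $\cG_c$ for some $c>0$. Lemma \ref{L2}
provides a matrix in $U\cap\overline{\cG_c}$ with algebraically independent
entries. Each function $\Pi(\cdot,q)$ is continuous, so this matrix satisfies
$\nu\ge c$. \qed

\begin{thebibliography}{99}

\bibitem{AGVY} M. Aka, A. Gorodnik, P. Vishe, Y. Yifrach, \textit{The fully
inhomogeneous $p$-adic Littlewood conjecture}, arXiv:2609.26137.

\bibitem{Ba} D. Badziahin, \textit{On multiplicatively badly approximable
numbers}, Mathematika 59 (2013), 31--55.

\bibitem{Bu1} Y. Bugeaud, \textit{Multiplicative Diophantine approximation}, in:
Dynamical systems and Diophantine approximation, S\'emin. Congr. 19, Soc. Math.
France, 2009.

\bibitem{Bu2} Y. Bugeaud, \textit{Around the Littlewood conjecture in
Diophantine approximation}, Publ. Math. Besan\c{c}on (2014), no. 1, 5--18.

\bibitem{CJ} S. Chow, O. Jones, \textit{A note on the $p$-adic inhomogeneous
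Littlewood conjecture}, arXiv:2610.15809.

\bibitem{CTV} G. Costakis, N. Tsirivas, V. Vlachou, \textit{Non-existence of
common hypercyclic entire functions for certain families of translation
operators}, Comput. Methods Funct. Theory 15 (2015), 393--401.

\bibitem{Dis} \textit{Disproof of the inhomogeneous version of Littlewood
conjecture}, preprint, December 2026, arXiv:2612.15829.

\bibitem{EKL} M. Einsiedler, A. Katok, E. Lindenstrauss, \textit{Invariant
measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math.
164 (2006), 513--560.

\bibitem{GV} A. Gorodnik, P. Vishe, \textit{Simultaneous Diophantine
approximation -- logarithmic improvements}, arXiv:1601.03525.

\bibitem{HSSZ} M. Hauke, A. Shubin, E. Stefanescu, A. Zafeiropoulos,
\textit{Circle coverings driven by arithmetic sequences: a percolation approach
to Diophantine approximation and fractal intersections}, arXiv:2604.02005.

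\bibitem{HJK} A. Haynes, J. L. Jensen, S. Kristensen, \textit{Metrical musings
on Littlewood and friends}, Proc. Amer. Math. Soc. 142 (2014), 457--466.

\bibitem{Kh} A. Khintchine, \textit{\"Uber eine Klasse linearer diophantischer
Approximationen}, Rend. Circ. Mat. Palermo 50 (1926), 170--195.

\bibitem{LS} E. Lindenstrauss, U. Shapira, \textit{Homogeneous orbit closures
and applications}, Ergodic Theory Dynam. Systems 32 (2012), 785--807.

\bibitem{dM} B. de Mathan, \textit{Numbers contravening a condition in density
modulo $1$}, Acta Math. Acad. Sci. Hungar. 36 (1980), 237--241.

\bibitem{MF} M. Mend\`es France, \textit{Sur les fractions continues
limit\'ees}, Acta Arith. 23 (1973), 207--215.

\bibitem{Mo} N. Moshchevitin, \textit{On certain Littlewood-like and
Schmidt-like problems in inhomogeneous Diophantine approximations},
arXiv:1101.5032.

\bibitem{Po} A. D. Pollington, \textit{On the density of sequence
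$\{n_k\xi\}$}, Illinois J. Math. 23 (1979), 511--515.

\bibitem{Sc1} J. Schleischitz, \textit{Disproof of the uniform Littlewood
conjecture}, arXiv:2603.12611.

\bibitem{Sc2} J. Schleischitz, \textit{On an inhomogeneous uniform Littlewood
type problem}, arXiv:2607.08114.

\bibitem{Sh} U. Shapira, \textit{A solution to a problem of Cassels and
Diophantine properties of cubic numbers}, Ann. of Math. 173 (2011), 543--557.

\end{thebibliography}

\end{document}
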